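\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bb}{\mathbf b}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\ini}{\mathrm{in}}
\allowdisplaybreaks

\begin{document}

\title[Force-free electrodynamics as a massless limit]{Force-free
electrodynamics as the massless electron limit of the relativistic
Vlasov--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

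\begin{abstract}
In a strongly magnetized plasma one commonly neglects the inertia of the
electrons and requires that the Lorentz force on them vanish. We justify this
force-free approximation from the three-dimensional collisionless relativistic
Vlasov--Maxwell system, with a fully self-consistent field. We construct global
weak solutions that obey a local energy--momentum inequality. As the electron
mass $\eps$ tends to zero, the fields and the ion distributions of all such
solutions converge strongly to those of a system of kinetic ions and force-free
electrons. Without ions, this system is force-free electrodynamics. The
convergence holds in every light cone in which the limit is smooth and its
electron current is timelike. It has the optimal rate $\eps^{1/2}$, and the
electrons need not be well prepared. It fails if that current is spacelike
somewhere. Without ions, we also obtain the rate $\eps^{1/4}$ for null currents
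that are geodesic and shear-free, such as the current of Michel's rotating
monopole.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

In the magnetospheres of pulsars and black holes, the energy of the
electromagnetic field exceeds that of the electrons by many orders of
magnitude. The electrons supply charge and current, but they can absorb almost
no momentum, and their equation of motion is replaced by the condition that the
Lorentz force on them vanish. This is the force-free approximation. It
underlies the models of Goldreich--Julian \cite{GJ}, Michel \cite{MI} and
Blandford--Znajek \cite{BZ}; see Gralla--Jacobson \cite{GRJA} for a survey.

These plasmas are collisionless, so the underlying model is the relativistic
Vlasov--Maxwell system. As far as we know, the passage from this system to the
force-free equations has so far rested on estimates of orders of magnitude and
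on simulations. The difficulty is that, as the electron mass tends to zero, the
cyclotron frequency, the plasma frequency and the growth rates of the kinetic
instabilities all become infinite. The purpose of this paper is to prove that
the limit nevertheless holds, with an optimal rate, when the limiting electron
current is timelike, and that it fails when this current is spacelike.

We consider electrons of mass $m_e$ and charge $-e$, and ions of mass $m_i$ and
charge $e$. Given a length $\ell$, we measure time in units of $\ell/c$, the
momenta of the two species in units of $m_ec$ and $m_ic$, the fields in units
of $\bar B=m_ic^2/(e\ell)$, and the densities in units of
$\bar B/(4\pi e\ell)$. One parameter remains,
$$
\eps=\frac{m_e}{m_i}=\frac{m_ec^2}{e\bar B\ell}\in(0,1].
$$
If there are no mobile ions, then $\bar B$ can be any typical field strength,
and $\eps$ is defined by the second expression. For $p\in\R^3$, a field
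$F=(E,B)$ and a distribution function $f(t,x,p)$, we write
\begin{gather*}
p^0=\sqrt{1+|p|^2},\qquad \hat p=p/p^0,\qquad K[F]=E+\hat p\times B,\\
N[f]=(n[f],j[f])=\int_{\R^3}(1,\hat p)f\,dp .
\end{gather*}
The distribution functions $f_\eps$ of the electrons and $g_\eps$ of the ions,
and the field $F_\eps=(E_\eps,B_\eps)$, satisfy
\begin{equation}\label{RVM}
(RVM)\quad\left\{
\begin{array}{l}
\partial_tf_\eps+\hat p\cdot\nabla_xf_\eps
 -\eps^{-1}K[F_\eps]\cdot\nabla_pf_\eps=0,\\[2pt]
\partial_tg_\eps+\hat p\cdot\nabla_xg_\eps+K[F_\eps]\cdot\nabla_pg_\eps=0,\\[2pt]
\partial_tE_\eps-\nabla\times B_\eps=j[f_\eps]-j[g_\eps],\quad
 \nabla\cdot E_\eps=b+n[g_\eps]-n[f_\eps],\\[2pt]
\partial_tB_\eps+\nabla\times E_\eps=0,\quad\nabla\cdot B_\eps=0,
\end{array}\right.
\end{equation}
for $t>0$ and $x,p\in\R^3$. Here $b\in C_c^\infty(\R^3)$ is a given density of
immobile charges. The choice $b=0$, $g_\eps=0$ gives the usual one-species
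system. We call $(f^\ini,g^\ini,F^\ini)$ \emph{finite energy data} if
$$
0\le f^\ini,g^\ini\in L^\infty(\R^6),\qquad
p^0f^\ini,\ p^0g^\ini\in L^1(\R^6),\qquad F^\ini\in L^2(\R^3),
$$
and the two divergence constraints in \eqref{RVM} hold.

Greek indices run from $0$ to $3$, Latin indices run from $1$ to $3$, and
$\partial_0=\partial_t$. Repeated indices are summed, and no metric is
involved. We set $Q_\tau=(0,\tau)\times\R^3$ and $[h]_0^\tau=h(\tau)-h(0)$. The
stress--energy tensors of a field and of a species are the symmetric matrices
$M[F]$ and $S[f]$ given by
\begin{gather*}
M^{00}=\tfrac12(|E|^2+|B|^2),\quad M^{0i}=(E\times B)_i,\quad
M^{ij}=M^{00}\delta_{ij}-E_iE_j-B_iB_j,\\
S^{\mu\nu}[f]=\int_{\R^3}p^\mu p^\nu f\,\frac{dp}{p^0}.
\end{gather*}
We denote by $M[F,F']$ the symmetric bilinear form with $M[F,F]=M[F]$. Let
$\cD$ be the closed convex cone generated by the matrices $M[F]$, $F\in\R^6$,
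and $(p^\mu p^\nu)$, $p\in\R^3$. Let
$\Gamma=\{\xi\in\R^4:\xi_0\ge|(\xi_1,\xi_2,\xi_3)|\}$. A function
$X\in C_c^\infty([0,\tau]\times\R^3;\R^4)$ is an \emph{admissible multiplier}
if, at every point,
\begin{equation}\label{adm}
X\in\Gamma,\qquad\text{and}\qquad
\partial_\mu X_\nu\,\Theta^{\mu\nu}\le0\quad\text{for all }\Theta\in\cD.
\end{equation}

Global weak solutions of the Vlasov--Maxwell system go back to DiPerna--Lions
\cite{DL}; see also Rein \cite{REIN}. Global classical solutions for one
species and large data are obtained in the recent preprint \cite{OAI}, which we
do not use. We work with weak solutions that retain a one-sided form of the
local conservation laws. The name is borrowed from Caffarelli--Kohn--Nirenberg
\cite{CKN}.

\begin{definition}\label{def}
A triple $(f_\eps,g_\eps,F_\eps)$ is a \emph{suitable weak solution} to (RVM),
with finite energy data $(f^\ini,g^\ini,F^\ini)$, if the following hold.

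(i) It solves \eqref{RVM} in the sense of distributions, is weakly continuous
on $[0,\infty)$ with values in $L^2$, and takes the given data. Moreover,
$0\le f_\eps\le\|f^\ini\|_\infty$, $0\le g_\eps\le\|g^\ini\|_\infty$, and the
total tensor
$$
\Theta_\eps=M[F_\eps]+\eps S[f_\eps]+S[g_\eps]
$$
belongs to $L^\infty(0,\infty;L^1(\R^3))$.

(ii) For every $\tau>0$ and every admissible multiplier $X$,
\begin{equation}\label{EM}
\Big[\int_{\R^3}X_\nu\Theta_\eps^{0\nu}dx\Big]_0^\tau\le
\int_{Q_\tau}\big(\partial_\mu X_\nu\Theta_\eps^{\mu\nu}
 -bX_iE_{\eps,i}\big)dxdt .
\end{equation}

(iii) For every $\tau>0$ and every $0\le\psi\in C_c^\infty([0,\tau]\times\R^3)$
with $\partial_t\psi+|\nabla\psi|\le0$,
\begin{equation}\label{CAS}
\Big[\int_{\R^6}\psi g_\eps^2\,dpdx\Big]_0^\tau\le
\int_{Q_\tau}\int_{\R^3}(\partial_t\psi+\hat p\cdot\nabla\psi)g_\eps^2\,dpdxdt .
\end{equation}
\end{definition}

Classical solutions with finite energy and bounded momenta satisfy \eqref{EM}
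and \eqref{CAS} with equality. In Proposition \ref{exist} we show that suitable
weak solutions exist for all finite energy data.

To find the limit, multiply the first equation of \eqref{RVM} by $\eps p$,
integrate in $p$, and let $\eps\to0$. If $N[f_\eps]\to n(1,v)$, one is led to
the hybrid force-free system
\begin{equation}\label{FF}
(FF)\quad\left\{
\begin{array}{l}
E+v\times B=0,\\[2pt]
\partial_tg+\hat p\cdot\nabla_xg+K[F]\cdot\nabla_pg=0,\\[2pt]
\partial_tE-\nabla\times B=nv-j[g],\quad\nabla\cdot E=b+n[g]-n,\\[2pt]
\partial_tB+\nabla\times E=0,\quad\nabla\cdot B=0 .
\end{array}\right.
\end{equation}
There is no evolution equation for $v$. Where $n$ and $B$ do not vanish, the
first equation and $\partial_t(E\cdot B)=0$ determine it:
\begin{equation}\label{vformula}
v=\frac{E\times B}{|B|^2}+
\frac{E\cdot\nabla\times E-B\cdot\nabla\times B+B\cdot j[g]}{n|B|^2}\,B .
\end{equation}
If $b=0$ and $g=0$, then the charge and current are $(\rho,J)=-n(1,v)$, and
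(FF) consists of Maxwell's equations together with $\rho E+J\times B=0$. This
is force-free electrodynamics. Its hyperbolicity for $|E|<|B|$ was studied by
Komissarov \cite{KO}, Pfeiffer--MacFadyen \cite{PM} and Carrasco--Reula
\cite{CR}. The electron current $-n(1,v)$ is timelike, null or spacelike
according as $|v|<1$, $|v|=1$ or $|v|>1$.

The rigorous results closest to ours fall into three groups. The massless
electron limit has been studied for electrostatic models with collisions, by
Bardos--Golse--Nguyen--Sentis \cite{BGNS}, Herda \cite{HE} and Flynn--Guo
\cite{FG}. There the collisions drive the electrons to a Maxwellian. Limits of
strong magnetic field were justified by Golse--Saint-Raymond \cite{GSR},
Brenier \cite{BR} and Filbet--Rodrigues \cite{FR} when the strong field is
prescribed, and by Bostan \cite{BO} for the Vlasov--Maxwell system in a
two-dimensional guiding-center regime. Finally, the quasineutral limit of the
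Vlasov--Maxwell system was treated by Brenier--Mauser--Puel \cite{BMP} and
Puel--Saint-Raymond \cite{PSR} for nearly monokinetic data, and by
Gagnebin--Iacobelli--Rege--Rossi \cite{GIRR} for analytic data. In that limit
the electrons keep their inertia and the speed of light becomes infinite. In
the problem considered here there are no collisions and no symmetry, the strong
field is itself an unknown, and the limit remains relativistic.

Our results are local in space and time. For $0<T<R$, set
$$
\Omega_t=\{x:|x|<R-t\},\qquad \cC=\{(t,x):0\le t\le T,\ |x|\le R-t\}.
$$
The center of the cone is of course immaterial. By a \emph{smooth solution} to
(FF) on $\cC$ we mean a solution $(F,g,n,v)$ that is $C^\infty$ up to the
boundary, with $g\ge0$ and $g=0$ for $p^0\ge P$, for some $P\ge1$. Such
solutions are constructed in Proposition \ref{lwp}, and matching data for (RVM)
in Proposition \ref{data}. We measure the distance between the solutions of the
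two systems by
\begin{gather*}
\cE_\eps(t)=\int_{\Omega_t}\Big(|F_\eps-F|^2+
 \int_{\R^3}\big(|g_\eps-g|^2+\eps p^0f_\eps\big)dp\Big)dx,\\
\cR_\eps(t,\lambda)=\int_{\Omega_t}\int_{p^0\ge\lambda}p^0g_\eps\,dpdx .
\end{gather*}
Our main result concerns timelike currents.

\begin{theorem}\label{thm1}
Let $(F,g,n,v)$ be a smooth solution to (FF) on $\cC$, with $|v|\le1-\delta$
for some $\delta>0$. Set $P'=P+1+T\|E\|_{L^\infty(\cC)}$. Then, for every
$\eps\in(0,1]$ and every suitable weak solution to (RVM),
\begin{equation}\label{main}
\sup_{0\le t\le T}\big(\cE_\eps(t)+\cR_\eps(t,P')\big)\le
C\big(\cE_\eps(0)+\cR_\eps(0,P)\big),
\end{equation}
where $C$ depends only on $T$, $\delta$, $P$ and the $L^\infty$ norms of $E$,
$\nabla_{t,x}v$ and $\nabla_pg$.

In particular, suppose that
\begin{equation}\label{same}
F_\eps(0)=F(0)\ \text{ and }\ g_\eps(0)=g(0)\ \text{ for }x\in\Omega_0,\qquad
\sup_\eps\int_{\Omega_0}\int_{\R^3}p^0f_\eps(0)\,dpdx<\infty .
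\end{equation}
Then, uniformly for $t\in[0,T]$,
$$
\|F_\eps-F\|_{L^2(\Omega_t)}+\|g_\eps-g\|_{L^2(\Omega_t\times\R^3)}
+\|p^0(g_\eps-g)\|_{L^1(\Omega_t\times\R^3)}=O(\eps^{1/2}),
$$
and $N[f_\eps]\to n(1,v)$ in the sense of distributions in the interior of
$\cC$, at the same rate.
\end{theorem}

Several of the basic exact solutions of force-free electrodynamics have a null
current; see \cite{MI} and Brennan--Gralla--Jacobson \cite{BGJ}. A field $v$
with $|v|=1$ is called \emph{geodesic and shear-free} if
$\partial_tv+v\cdot\nabla v=0$ and if, at each point,
$\xi_i\xi_j\partial_iv_j$ takes the same value for all unit vectors
$\xi\perp v$.

\begin{theorem}\label{thm2}
Let $(F,0,n,v)$ be a smooth solution to (FF) on $\cC$, with $|E|<|B|$. Suppose
that $|v|=1$ and that $v$ is geodesic and shear-free. Then, for every
$\eps\in(0,1]$ and every suitable weak solution to (RVM) with $g_\eps=0$,
$$
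\sup_{0\le t\le T}\cE_\eps(t)\le C\big(\cE_\eps(0)^{1/2}+\cE_\eps(0)\big),
$$
where $C$ depends only on $\cC$ and $(F,n,v)$. In particular, under
\eqref{same}, $\|F_\eps-F\|_{L^2(\Omega_t)}=O(\eps^{1/4})$ uniformly for
$t\in[0,T]$.
\end{theorem}

The last theorem shows that the rate in Theorem \ref{thm1} is optimal, and that
$|v|=1$ is the threshold for the validity of the approximation.

\begin{theorem}\label{thm3}
(i) There are a solution to (FF) as in Theorem \ref{thm1}, finite energy data
independent of $\eps$ and satisfying \eqref{same}, and $c_0>0$, such that for
all small $\eps$ every suitable weak solution with these data obeys
$$
\sup_{0\le t\le T}\|F_\eps-F\|_{L^2(\Omega_t)}\ge c_0\,\eps^{1/2}.
$$

(ii) Let $(F,g,n,v)$ be a smooth solution to (FF) on $\cC$ such that $n>0$ and
$|v|>1$ at some point. Then there is $c_0>0$ such that, for every $\eps$ and
every suitable weak solution, whatever its data,
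$$
\sup_{0\le t\le T}\big(\|F_\eps-F\|_{L^2(\Omega_t)}
+\|g_\eps-g\|_{L^1(\Omega_t\times\R^3)}\big)\ge c_0 .
$$
\end{theorem}

\begin{remark}
(i) Apart from Gauss' law, the convergence requires of the electrons only that
$\eps\int_{\Omega_0}\int p^0f_\eps(0)\,dpdx\to0$. Their distribution may be
rough, hot or two-stream unstable, and their initial current need not be close
to $-nv$. Under \eqref{same}, estimate \eqref{main} also shows that
$\int_{\Omega_t}\int p^0f_\eps\,dpdx$ stays bounded, although the force in the
electron equation carries the factor $\eps^{-1}$. No smallness of $T$ is
needed, and the constant in \eqref{main} does not depend on $R$.

(ii) In spherical coordinates, Michel's monopole is
$$
B=\frac{q}{r^2}e_r-\frac{q\varpi\sin\vartheta}{r}e_\varphi,\quad
E=-\frac{q\varpi\sin\vartheta}{r}e_\vartheta,\quad
n=\frac{2q\varpi\cos\vartheta}{r^2},\quad v=e_r,
$$
with $b=0$ and constants $q,\varpi>0$. Theorem \ref{thm2} applies to it in any
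cone over the half-space $x_3>0$, where $n>0$.

(iii) Theorem \ref{thm1} restricts the electron current, not the total current.
For example, any divergence-free $B(x)$ with $(\nabla\times B)\times B=0$ is
covered: take $b=0$, $E=0$, $g=g(|p|)$ with $n=n[g]>\max|\nabla\times B|$, and
$v=-n^{-1}\nabla\times B$.

(iv) Two cases are not decided here. One is that of the remaining solutions
with $\max|v|=1$. The other is that of a spacelike current carried by
counterstreaming electrons and positrons, which requires a second light species
in (RVM).
\end{remark}

The proofs rest on a modulated energy, in the sense of Dafermos \cite{DA} and
Brenier \cite{BR}. We make no attempt to describe $f_\eps$. Instead, we
contract the tensor $M[F_\eps-F]+\eps S[f_\eps]$ with $(1,-v)$. When the power
and force exerted by a field $(E,B)$ on a source $(\rho,J)$ are contracted with
this vector, the result factors as
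$$
(J-\rho v)\cdot(E+v\times B).
$$
The second factor vanishes for the limit field, so the current $j[f_\eps]$,
over which we have no strong control, drops out. The first factor vanishes for
the limit electron current, so the component of $E_\eps$ along $B$ drops out as
well. The contraction of a modulated stress--energy tensor with the limit
four-velocity was used by Salvi \cite{SA}, in the semiclassical limit of the
Klein--Gordon--Maxwell system. The contraction of $M$ with a timelike vector in
the kernel of the field is the symmetrizer of Carrasco--Reula \cite{CR}. To
handle weak solutions, we combine one inequality for (RVM) with exact
identities involving the smooth solution, as in Serrin's uniqueness argument
\cite{SE}; for its use between two different systems, see Li--Titi \cite{LT}.

Three further points need care. First, the momentum balance is needed for weak
solutions. We obtain \eqref{EM} by adding the same diffusion in $x$ to all the
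equations, since the energy and momentum that it dissipates form a vector in
$\Gamma$. For a formulation with defect measures, see \cite{PSR}. Second, the
energy of the ions is not small. We control the slow ions in $L^2$ and the fast
ions by their energy, and separate them by an expanding cutoff in $p$. Third,
the modulated energy degenerates when $|v|=1$. In that case we tilt $v$
slightly towards the drift velocity $E\times B/|B|^2$, and show that the growth
rate does not depend on the tilt.

Section \ref{sec2} contains some preliminary lemmas. Solutions to the two
systems are constructed in Section \ref{sec3}. Theorems \ref{thm1}, \ref{thm2}
and \ref{thm3} are proved in Sections \ref{sec4}, \ref{sec5} and \ref{sec6}.

\section{Preliminaries}\label{sec2}

For $u\in\R^3$ and a symmetric matrix $\Theta$, set
$$
e_u(\Theta)=\Theta^{00}-u_i\Theta^{0i}.
$$
The first lemma is the classical dominant energy condition. We include the
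proof because \eqref{nullcomp} comes from the same computation.

\begin{lemma}\label{dec}
Let $\Theta\in\cD$, $\xi,\zeta\in\Gamma$ and $|u|\le1$. Then
\begin{gather}
\Theta^{\mu\nu}\xi_\mu\zeta_\nu\ge0,\qquad|\Theta^{\mu\nu}|\le\Theta^{00},\qquad
(1-|u|)\Theta^{00}\le e_u(\Theta)\le2\Theta^{00},\label{dec1}\\
|\Theta^{01}-\Theta^{31}|,\ \ |\Theta^{02}-\Theta^{32}|,\ \
\tfrac12|\Theta^{11}+\Theta^{22}|\ \le\ \Theta^{00}-\Theta^{03}.\label{nullcomp}
\end{gather}
Moreover, for every $F=(E,B)$,
\begin{equation}\label{good}
|E+u\times B|^2\le2e_u(M[F]).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to check \eqref{dec1} and \eqref{nullcomp} on the generators of
$\cD$. For $(p^\mu p^\nu)$ they follow from $|p|\le p^0$ and
$p_1^2+p_2^2\le2p^0(p^0-p_3)$. For $M=M[F]$, the last two statements in
\eqref{dec1} are immediate from the definition. Put $a_1=E_1-B_2$,
$a_2=E_2+B_1$, $r=a_1^2+a_2^2$ and $s=E_3^2+B_3^2$. Then $M^{11}+M^{22}=s$, and
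$$
\big(M^{\mu0}-M^{\mu3}\big)_{\mu=0,\dots,3}=
\Big(\frac{s+r}2,\ E_3a_1+B_3a_2,\ E_3a_2-B_3a_1,\ \frac{s-r}2\Big).
$$
The squares of the last three entries add up to $sr+(s-r)^2/4=(s+r)^2/4$, so
this vector lies in $\Gamma$. This proves \eqref{nullcomp}, and also the first
inequality of \eqref{dec1} for $\zeta=(1,0,0,-1)$. The rotations of this vector
generate $\Gamma$, so the general case follows. Finally,
$|E+u\times B|^2=|E|^2-2u\cdot(E\times B)+|u\times B|^2$, which gives
\eqref{good}.
\end{proof}

For a field $F=(E,B)$ and a four-current $\bJ=(\rho,J)$, define
$$
F^*=(B,-E),\quad \bJ[F]=(\nabla\cdot E,\ \nabla\times B-\partial_tE),\quad
L(F,\bJ)=(J\cdot E,\ \rho E+J\times B).
$$
With $\bb=(b,0)$, Maxwell's equations in (RVM) and (FF) read
$\bJ[F_\eps^*]=\bJ[F^*]=0$ and
\begin{equation}\label{currents}
\bJ[F_\eps]=\bb+N[g_\eps]-N[f_\eps],\qquad \bJ[F]=\bb+N[g]-n(1,v).
\end{equation}

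\begin{lemma}\label{poynting}
(i) For all $u\in\R^3$, $F$ and $\bJ=(\rho,J)$,
\begin{equation}\label{factor}
(1,-u)\cdot L(F,\bJ)=(J-\rho u)\cdot(E+u\times B).
\end{equation}

(ii) For every locally Lipschitz field $F$,
\begin{equation}\label{div}
\partial_\mu M^{\mu\nu}[F]=-L^\nu(F,\bJ[F])-L^\nu(F^*,\bJ[F^*]).
\end{equation}

(iii) Let $F$ be smooth on $\cC$, with $\bJ[F^*]=0$. Let $F'$ be either $F$ or
the field of a suitable weak solution. Let $X\in C^\infty([0,T]\times\R^3;\R^4)$
be supported in $\{|x|+t<R\}$. Then, for $\tau\in[0,T]$,
\begin{multline*}
\Big[\int_{\R^3}2X_\nu M^{0\nu}[F,F']\,dx\Big]_0^\tau\\
=\int_{Q_\tau}\Big(2\partial_\mu X_\nu M^{\mu\nu}[F,F']
-X\cdot L(F,\bJ[F'])-X\cdot L(F',\bJ[F])\Big)dxdt .
\end{multline*}
\end{lemma}

\begin{proof}
Part (i) follows from $u\cdot(J\times B)=-J\cdot(u\times B)$ and
$u\cdot(u\times B)=0$. Part (ii) follows from
$\nabla\cdot(E\times B)=B\cdot\nabla\times E-E\cdot\nabla\times B$ and
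$$
(\partial_iM^{ij})_{j}=E\times(\nabla\times E)-(\nabla\cdot E)E
+B\times(\nabla\times B)-(\nabla\cdot B)B .
$$
If $F'$ is Lipschitz, (iii) is obtained by polarizing \eqref{div} and
integrating by parts. For a weak solution, we mollify $F'$ in $x$. The result
is Lipschitz and solves Maxwell's equations with the mollified sources. The
identity is linear in $F'$, and $\bJ[F']\in L^\infty(0,T;L^1)$, so we can
remove the mollification.
\end{proof}

We also need the averaging lemma of \cite{DL}, uniformly with respect to a
diffusion in $x$.

\begin{lemma}\label{average}
Let $O\subset\R^3$ be a ball, $\varphi\in C_c^\infty(O)$ and $\kappa\ge0$.
Suppose that $h,G_0,G\in L^2(\R^4\times O)$ and
$\partial_th+\hat p\cdot\nabla_xh-\kappa\Delta_xh=G_0+\nabla_p\cdot G$. Then
$$
\Big\|\int h\varphi\,dp\Big\|_{H^{1/4}(\R^4)}\le
C(\|h\|_2+\|G_0\|_2+\|G\|_2),
$$
where $C$ depends only on $O$ and $\varphi$.
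\end{lemma}

\begin{proof}
Take the Fourier transform $\mathcal F$ in $(t,x)$, with dual variables
$(\sigma,\xi)$. Only $r=|(\sigma,\xi)|\ge1$ needs attention. Put
$a=\sigma+\hat p\cdot\xi$. For all $s>0$, the set $\{p\in O:|a|\le s\}$ has
measure at most $Cs/r$. Indeed, if $|\sigma|\ge2|\xi|$, then $|a|\ge r/3$.
Otherwise $|\xi|\ge r/3$, and we use that $p\mapsto\hat p$ is a diffeomorphism.
Let $\lambda=r^{1/2}$ and $m=\lambda+\kappa|\xi|^2+ia$. Since
$|m|^2\ge\lambda^2+a^2$, we get
$\int_O|m|^{-2k}dp\le C\lambda^{1-2k}/r$ for $k=1,2$. Also
$|\nabla_pm|\le r$. We write
$\mathcal Fh=m^{-1}\mathcal F(\lambda h+G_0+\nabla_p\cdot G)$ and integrate by
parts in $p$. The Cauchy--Schwarz inequality gives
$$
\Big|\int\varphi\,\mathcal Fh\,dp\Big|\le C\Big(\frac\lambda r\Big)^{1/2}
\Big(\|\mathcal Fh\|_{L^2_p}+\frac1\lambda\|\mathcal FG_0\|_{L^2_p}
+\Big(\frac1\lambda+\frac r{\lambda^2}\Big)\|\mathcal FG\|_{L^2_p}\Big).
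$$
As $(\lambda/r)^{1/2}=r^{-1/4}$, the lemma follows from Plancherel's theorem.
\end{proof}

\section{Existence of solutions to the two systems}\label{sec3}

We start with (RVM). Here $\eps$ is fixed, and we omit it as a subscript. For
$\kappa>0$, consider the viscous system
\begin{equation}\label{visc}
\left\{
\begin{array}{l}
\partial_tf+\hat p\cdot\nabla_xf-\eps^{-1}K[F]\cdot\nabla_pf=\kappa\Delta_xf,\\[2pt]
\partial_tg+\hat p\cdot\nabla_xg+K[F]\cdot\nabla_pg=\kappa\Delta_xg,\\[2pt]
\partial_tE-\nabla\times B=j[f]-j[g]+\kappa\Delta E,\\[2pt]
\partial_tB+\nabla\times E=\kappa\Delta B .
\end{array}\right.
\end{equation}

\begin{proposition}[The viscous system]\label{viscous}
Let $0\le f(0),g(0)\in C_c^\infty(\R^6)$, and let $F(0)\in H^m(\R^3)$ for all
$m$, with $\nabla\cdot B(0)=0$. Then \eqref{visc} has a global smooth solution,
with bounded momenta on bounded time intervals. The functions $f,g$ are
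nonnegative, and their maxima and the total energy do not increase. Moreover,
$\nabla\cdot B=0$, the function $\beta=\nabla\cdot E-n[g]+n[f]$ solves
$\partial_t\beta=\kappa\Delta\beta$, and $\Theta=M[F]+\eps S[f]+S[g]$ satisfies
\begin{equation}\label{viscbal}
\partial_\mu\Theta^{\mu\nu}=-L^\nu(F,(\beta,0))+\kappa\Delta\Theta^{0\nu}
-2\kappa\sum_{i}M^{0\nu}[\partial_iF].
\end{equation}
\end{proposition}

\begin{proof}
For a given $F$, each of the first two equations is solved by averaging the
data over a measure-preserving flow with additive Brownian noise in $x$. Hence
positivity and mass are preserved, and the maximum does not increase. If $Y(t)$
denotes the largest value of $p^0$ on the supports of $f$ and $g$ up to time
$t$, then
\begin{equation}\label{supp}
Y(t)\le Y(0)+\eps^{-1}\int_0^t\|E\|_\infty ds .
\end{equation}
The coupling terms contain no derivative of $F$ in the kinetic equations, and
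no derivative of $f,g$ in the field equations. The usual iteration, bounded in
$H^m$ for $m\ge5$ and contracting in $L^2$, therefore gives a local smooth
solution. By the Moser inequalities, it continues as long as $Y$,
$\|\nabla_{x,p}(f,g)\|_\infty$ and $\int_0^t\|F\|_{W^{1,\infty}}ds$ stay finite.

Taking the divergence of the field equations, and integrating the kinetic
equations in $p$, we get the statements on $\nabla\cdot B$ and $\beta$.
Multiplying the kinetic equations by $\eps p^\nu$ and $p^\nu$ gives
$$
\partial_\mu(\eps S[f]+S[g])^{\mu\nu}=L^\nu(F,N[g]-N[f])
+\kappa\Delta(\eps S[f]+S[g])^{0\nu}.
$$
On the other hand, \eqref{div} gives
$$
\partial_\mu M^{\mu\nu}[F]=-L^\nu\big(F,(\beta,0)+N[g]-N[f]\big)
+2\kappa M^{0\nu}[F,\Delta F].
$$
Since $2M[F,\Delta F]=\Delta M[F]-2\sum_iM[\partial_iF]$, the sum is
\eqref{viscbal}. Its component $\nu=0$ shows that the energy
$\int\Theta^{00}dx$ does not increase.

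It remains to exclude blow-up on a bounded time interval. The constants below
may depend on this interval, on $\kappa$, $\eps$, and on the data. As $f$ is
bounded, we have $n[f]\le CY^3$ and $n[f]^{4/3}\le C\int p^0f\,dp$, and the same
holds for $g$. Thus $\|j[f]-j[g]\|_2\le CY$. The Maxwell group is unitary on
$H^m$ and commutes with the heat semigroup, so Duhamel's formula yields
$$
\|F(t)\|_\infty\le C\|F(0)\|_{H^2}+C\int_0^t(t-s)^{-3/4}Y(s)\,ds\le CY(t).
$$
By \eqref{supp} and the Gronwall inequality, $Y$ is bounded. The $L^2$ estimates
for $f$ and $g$ give $\nabla_x(f,g)\in L^2_tL^2_{x,p}$, and so
$j[f]-j[g]\in L^2_tH^1$. Parabolic regularity then gives
$F\in L^2_tH^3\subset L^2_tW^{1,\infty}$. Finally, we differentiate the kinetic
equations, and the maximum principle bounds $\|\nabla_{x,p}(f,g)\|_\infty$.
Hence the solution is global.
\end{proof}

\begin{proposition}[Suitable weak solutions]\label{exist}
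For every $\eps\in(0,1]$ and all finite energy data, (RVM) has a suitable weak
solution.
\end{proposition}

\begin{proof}
Let $\eta_k$ be a standard mollifier in $x$ at scale $1/k$. Choose
$\bar f_k\in C_c^\infty(\R^6)$ with $0\le\bar f_k\le\|f^\ini\|_\infty$ and
$\|p^0(\bar f_k-f^\ini)\|_1\le k^{-2}$, and choose $\bar g_k$ in the same way.
Let $(f_k,g_k,F_k)$ solve \eqref{visc} with $\kappa=1/k$ and data
$\eta_k*(\bar f_k,\bar g_k,F^\ini)$. Since $\|\eta_k\|_2=Ck^{3/2}$, Gauss' law
for the data gives $\|\beta_k(0)-\eta_k*b\|_2\le Ck^{-1/2}$. Therefore
$\beta_k\to b$ in $L^2(\R^3)$, locally uniformly in time.

The sequences $f_k,g_k$ are bounded in $L^\infty$, and the energies are bounded.
By \eqref{visc}, the pairings of $f_k,g_k,F_k$ with a fixed test function are
uniformly Lipschitz in $t$. Along a subsequence, $(f_k,g_k,F_k)(t)$ thus
converges weakly in $L^2$, for every $t$, to a weakly continuous limit
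$(f,g,F)(t)$ with the given data. The energy bound gives $N[f_k]\to N[f]$ and
$N[g_k]\to N[g]$ in the sense of distributions, so Maxwell's equations hold.

Next we apply Lemma \ref{average} to $f_k$ and $g_k$, multiplied by a cutoff in
time. It shows that, for every $\varphi\in C_c^\infty(\R^3)$, the averages
$\int f_k\varphi\,dp$ and $\int g_k\varphi\,dp$ converge strongly in
$L^2_{\rm loc}((0,\infty)\times\R^3)$. Hence the products with $F_k$ pass to the
limit against test functions of the form $\zeta(t,x)\varphi(p)$, and the Vlasov
equations hold. The bounds in Definition \ref{def} (i) follow by weak lower
semicontinuity.

Let $X$ be an admissible multiplier. By Lemma \ref{dec},
$X_\nu M^{0\nu}[\partial_iF_k]\ge0$. So \eqref{viscbal} implies
\begin{multline*}
\int_{\R^3}X_\nu\Theta_k^{0\nu}(\tau)\,dx
-\int_{Q_\tau}\partial_\mu X_\nu\Theta_k^{\mu\nu}dxdt\\
\le\int_{\R^3}X_\nu\Theta_k^{0\nu}(0)\,dx
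-\int_{Q_\tau}\beta_kX_iE_{k,i}\,dxdt+\frac Ck .
\end{multline*}
The right-hand side converges to the corresponding terms of \eqref{EM}. By
\eqref{adm}, the left-hand side is a sum of nonnegative quadratic forms in
$F_k$ and of integrals of $f_k,g_k$ against nonnegative continuous weights. It
is therefore weakly lower semicontinuous, and \eqref{EM} follows. The same
argument, applied to
$$
(\partial_t+\hat p\cdot\nabla_x+K[F_k]\cdot\nabla_p)g_k^2\le k^{-1}\Delta_xg_k^2,
$$
gives \eqref{CAS}.
\end{proof}

We turn to (FF). The next proof uses the symmetrizer of \cite{CR}.

\begin{proposition}[Smooth solutions to the limit system]\label{lwp}
Let $F_0=(E_0,B_0)$ and $g_0\ge0$ be smooth for $x\in\overline\Omega_0$, with
$g_0$ compactly supported in $p$. Suppose that, on $\overline\Omega_0$,
$$
\nabla\cdot B_0=0,\quad E_0\cdot B_0=0,\quad|E_0|<|B_0|,\quad
n_0:=b+n[g_0]-\nabla\cdot E_0>0 .
$$
Then, for some $T>0$, (FF) has a smooth solution on $\cC$ with these data and
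with $n>0$. If the velocity $v_0$ given by \eqref{vformula} satisfies $|v_0|<1$
on $\overline\Omega_0$, then $T$ can be chosen so that $|v|<1$ on $\cC$.
\end{proposition}

\begin{proof}
For $|u|<1$ and $U=(1,-u)$, define symmetric $6\times6$ matrices $A^\mu(u)$ by
$F'\cdot A^\mu(u)F=2U_\nu M^{\mu\nu}[F,F']$. The matrix $A^0(u)$ is positive
definite by Lemma \ref{dec}, and
$$
A^0(u)F'=(E'+u\times B',\ B'-u\times E').
$$
Let $F$ be any smooth field, with $\bJ[F]=(\rho,J)$ and
$\bJ[F^*]=(\rho^*,J^*)$. We polarize \eqref{div} with a constant field $F'$ and
use \eqref{factor}. This gives
\begin{equation}\label{symid}
A^\mu(u)\partial_\mu F=-A^0(u)\,(J-\rho u,\ J^*-\rho^*u).
\end{equation}

Consider the smooth hypersurface $\cN=\{F\in\R^6:E\cdot B=0,\ |E|<|B|\}$. For
$F\in\cN$, the drift velocity $w=E\times B/|B|^2$ satisfies $|w|<1$ and
$E+w\times B=0$. A vector $F'$ is tangent to $\cN$ at $F$ exactly when
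$E'\cdot B+E\cdot B'=0$, that is, when $B\cdot(E'+w\times B')=0$. Hence
$A^0(w)$ maps the tangent space $T_F\cN$ onto the orthogonal complement of
$(B,0)$. Put $Z=j[g]-(b+n[g])w$. We look for $F$ with values in $\cN$, and for
$g$ solving the Vlasov equation in \eqref{FF}, such that
\begin{equation}\label{proj}
A^\mu(w)\partial_\mu F+A^0(w)(Z,0)\ \perp\ T_F\cN .
\end{equation}
By \eqref{symid}, condition \eqref{proj} is equivalent to
\begin{equation}\label{proj2}
(J-\rho w-Z)\times B=0,\qquad J^*=\rho^*w .
\end{equation}

Extend $F_0$ to a slightly larger ball as a smooth map into $\cN$, and choose a
smooth frame $F_1,\dots,F_5$ of $T_{F_0}\cN$ on that ball. Compose these maps
with $x\mapsto\vartheta(x)x$, where $0\le\vartheta\le1$ is a cutoff supported in
the larger ball and equal to $1$ on $\overline\Omega_0$. They are then defined
on $\R^3$ and constant for large $|x|$. Extend $g_0$ to a function in
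$C_c^\infty(\R^6)$. With $\Pi$ the nearest point projection onto $\cN$, write
$$
F=\Phi(x,y):=\Pi\Big(F_0(x)+\sum_{k=1}^5y_kF_k(x)\Big),
$$
for small $y\in\R^5$. Then \eqref{proj} becomes
$$
(D_y\Phi)^{\sf T}A^\mu(w)D_y\Phi\ \partial_\mu y=G(x,y,N[g]),\qquad y(0)=0,
$$
where $G$ is smooth and $G(\cdot,0,0)$ has compact support. This system is
symmetric hyperbolic. Its coupling with the Vlasov equation loses no
derivative, because $\|N[g]\|_{H^m}\le C\|g\|_{H^m}$ for bounded momenta, and
the momentum support grows at speed at most $\|E\|_\infty$. The standard
iteration \cite[Chapter 2]{MA}, in $H^m(\R^3)\times H^m(\R^6)$ with $m\ge5$,
gives a smooth solution on some interval $[0,T]$.

Since $\partial_t\rho^*+\nabla\cdot J^*=0$ identically, \eqref{proj2} yields
$\partial_t\rho^*+\nabla\cdot(\rho^*w)=0$. As $|w|<1$ and $\rho^*(0)=0$ on
$\Omega_0$, we get $\rho^*=0$ and $J^*=0$ on $\cC$. Similarly, $g\ge0$ over
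$\cC$. Define $n=b+n[g]-\rho$, which is positive on $\cC$ if $T$ is small, and
$v=(j[g]-J)/n$. Then $n(v-w)=-(J-\rho w-Z)$ is parallel to $B$, so
$E+v\times B=0$. Thus (FF) holds. The last statement follows by continuity.
\end{proof}

\begin{proposition}[Matching data]\label{data}
Let $(F,g,n,v)$ be a smooth solution to (FF) on $\cC$ with $n(0)\ge0$. Let
$\varphi(p)$ be a bounded probability density with $p^0\varphi\in L^1$. Then
there are finite energy data such that, for $x\in\Omega_0$,
$$
F^\ini=F(0),\qquad g^\ini=g(0),\qquad f^\ini=n(0,x)\varphi(p),
$$
and $g^\ini=0$ for $x\notin\Omega_0$.
\end{proposition}

\begin{proof}
By the Poincar\'e lemma, $B(0)=\nabla\times a$ with $a$ smooth on
$\overline\Omega_0$. Extend $a$ and $E(0)$ to functions in $C_c^\infty(\R^3)$.
Choose $R_1>R$ so that their supports and that of $b$ lie in $\{|x|<R_1\}$. Let
$E_1\in L^2$ be the radial field that vanishes on $\Omega_0$ and satisfies
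$\nabla\cdot E_1=\mathbf 1_{\{R<|x|<R_1\}}$. Set $B^\ini=\nabla\times a$,
$E^\ini=E(0)-\lambda E_1$, and $g^\ini=\mathbf 1_{\Omega_0}g(0)$. For large
$\lambda$, the function $n^\ini=b+n[g^\ini]-\nabla\cdot E^\ini$ is nonnegative,
bounded and compactly supported, and it equals $n(0)$ on $\Omega_0$. We take
$f^\ini=n^\ini\varphi$.
\end{proof}

\section{Strong convergence I: the timelike case}\label{sec4}

In this section and the next, $(F,g,n,v)$ is a smooth solution to (FF) on
$\cC$, and $(f_\eps,g_\eps,F_\eps)$ is a suitable weak solution to (RVM). We
write
$$
\tilde F=(\tilde E,\tilde B)=F_\eps-F,\qquad\tilde g=g_\eps-g .
$$
Let $\theta$ be a smooth nonincreasing function, supported in $(-\infty,R)$ and
equal to $1$ on $(-\infty,R']$ for some $R'\in(T,R)$. For $\Lambda\ge0$, set
$$
\psi(t,x)=e^{-\Lambda t}\theta(|x|+t).
$$
This function is smooth on $[0,T]\times\R^3$, and
$\partial_t\psi+|\nabla\psi|=-\Lambda\psi$. No constant below depends on
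$\theta$. For a vector field $u$, put
$$
D_u(\Theta)=-\partial_tu_j\,\Theta^{0j}-\partial_iu_j\,\Theta^{ij}.
$$
The following inequality will be used with $u=v$ in this section, and with a
different choice of $u$ in the next.

\begin{proposition}[Modulated stress--energy inequality]\label{rel}
Let $u$ be a smooth vector field on $\cC$, and let $\Lambda\ge\Lambda_0\ge0$.
Suppose that
\begin{equation}\label{hyp}
|u|\le1,\qquad E+u\times B=0,\qquad
|D_u(\Theta)|\le\Lambda_0e_u(\Theta)\quad\text{for all }\Theta\in\cD .
\end{equation}
Then $X=\psi\,(1,-u)$ satisfies
\begin{equation}\label{damp}
\partial_\mu X_\nu\Theta^{\mu\nu}\le-(\Lambda-\Lambda_0)\psi\,e_u(\Theta)
\quad\text{for all }\Theta\in\cD .
\end{equation}
Moreover, with $\Xi=M[\tilde F]+\eps S[f_\eps]+S[g_\eps]$, we have for all
$\tau\in[0,T]$
\begin{align}
\Big[\int_{\R^3}\psi\,e_u(\Xi)\,dx\Big]_0^\tau
\le{}&\int_{Q_\tau}\partial_\mu X_\nu\Xi^{\mu\nu}dxdt\nonumber\\
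&+\int_{Q_\tau}\psi\,\big(j[g]-n[g]u-n(v-u)\big)\cdot
(\tilde E+u\times\tilde B)\,dxdt .\label{relineq}
\end{align}
\end{proposition}

\begin{proof}
Let $U=(1,-u)$ and $\xi=(1,x/|x|)$. Both vectors lie in $\Gamma$, and
$$
\partial_\mu X_\nu\Theta^{\mu\nu}
=e^{-\Lambda t}\theta'(|x|+t)\,\Theta^{\mu\nu}\xi_\mu U_\nu
+\psi\big(D_u(\Theta)-\Lambda e_u(\Theta)\big).
$$
The first term is nonpositive by Lemma \ref{dec}. This proves \eqref{damp}, and
shows that $X$ is an admissible multiplier.

We have $\Xi=\Theta_\eps-2M[F,F_\eps]+M[F]$. For the first term we use
\eqref{EM}, noting that $bX_iE_{\eps,i}=X\cdot L(F_\eps,\bb)$. For the other
two we use Lemma \ref{poynting} (iii), with $F'=F_\eps$ and $F'=F$. Adding the
three relations, we obtain
$$
\Big[\int_{\R^3}\psi\,e_u(\Xi)\,dx\Big]_0^\tau\le
\int_{Q_\tau}\big(\partial_\mu X_\nu\Xi^{\mu\nu}+\psi I\big)dxdt,
$$
where
$$
I=U\cdot L(F_\eps,\bJ[F]-\bb)+U\cdot L(F,\bJ[F_\eps]-\bJ[F]).
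$$
By \eqref{factor} and $E+u\times B=0$, we have $U\cdot L(F,\bJ)=0$ for every
$\bJ$. Hence the second term of $I$ vanishes, and in the first we may replace
$F_\eps$ by $\tilde F$. By \eqref{currents} and \eqref{factor},
$$
I=U\cdot L\big(\tilde F,N[g]-n(1,v)\big)
=\big(j[g]-n[g]u-n(v-u)\big)\cdot(\tilde E+u\times\tilde B),
$$
which gives \eqref{relineq}.
\end{proof}

For the rest of this section, suppose that $|v|\le1-\delta$. By \eqref{dec1},
the field $u=v$ satisfies \eqref{hyp} with
$\Lambda_0=12\delta^{-1}\|\nabla_{t,x}v\|_\infty$. For this choice, the last
integral in \eqref{relineq} involves only the ions. It is linear in $\tilde F$,
and we now make it quadratic by removing the slow ions from $\Xi$.

Let $\alpha=\|E\|_{L^\infty(\cC)}$. Fix a smooth nondecreasing function
$\omega_0$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set
$$
\omega(t,p)=\omega_0(p^0-P-\alpha t),\qquad
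\omega'(t,p)=\omega_0'(p^0-P-\alpha t).
$$
For $t\in[0,T]$ we have
\begin{equation}\label{omega}
\mathbf 1_{\{p^0\ge P'\}}\le\omega\le\mathbf 1_{\{p^0\ge P\}},\qquad
\omega g=\omega'g=0 .
\end{equation}

\begin{proposition}[The field, the electrons and the fast ions]\label{fast}
Let $\Lambda\ge\Lambda_0$ and
$\Sigma=M[\tilde F]+\eps S[f_\eps]+S[\omega g_\eps]$. Then, for
$\tau\in[0,T]$,
$$
\Big[\int_{\R^3}\psi\,e_v(\Sigma)\,dx\Big]_0^\tau\le
\int_{Q_\tau}\psi\Big(-(\Lambda-\Lambda_0)e_v(\Sigma)
+C_1|\tilde F|^2+C_1\int_{\R^3}\tilde g^2dp\Big)dxdt,
$$
where $C_1$ depends only on $P'$.
\end{proposition}

\begin{proof}
Let $X=\psi(1,-v)$. We test the equation for $g_\eps$ with
$$
(1-\omega)X_\nu p^\nu=\psi(1-\omega)(p^0-v\cdot p),
$$
which is smooth and compactly supported. Observe that
$$
K[F_\eps]\cdot\nabla_p(p^0-v\cdot p)
=(\hat p-v)\cdot(E_\eps+v\times B_\eps)
=(\hat p-v)\cdot(\tilde E+v\times\tilde B).
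$$
Also, since $\alpha\ge\hat p\cdot E$, $g_\eps\ge0$ and $\omega'g=0$,
$$
g_\eps\big(\partial_t+K[F_\eps]\cdot\nabla_p\big)(1-\omega)
=g_\eps\,\omega'(\alpha-\hat p\cdot E_\eps)
\ge-\tilde g\,\omega'\,\hat p\cdot\tilde E .
$$
Therefore the tensor $S'=S[(1-\omega)g_\eps]=\Xi-\Sigma$ satisfies
\begin{align*}
\Big[\int_{\R^3}\psi\,e_v(S')\,dx\Big]_0^\tau\ge{}&
\int_{Q_\tau}\partial_\mu X_\nu S'^{\mu\nu}dxdt\\
&+\int_{Q_\tau}\int_{\R^3}\psi(1-\omega)g_\eps(\hat p-v)\cdot
(\tilde E+v\times\tilde B)\,dpdxdt\\
&-\int_{Q_\tau}\int_{\R^3}\psi(p^0-v\cdot p)\,\tilde g\,\omega'\,
\hat p\cdot\tilde E\,dpdxdt .
\end{align*}
We subtract this from \eqref{relineq} with $u=v$. By \eqref{omega},
$j[g]-n[g]v=\int(1-\omega)g(\hat p-v)\,dp$, and so
\begin{multline*}
\Big[\int_{\R^3}\psi\,e_v(\Sigma)\,dx\Big]_0^\tau\le
\int_{Q_\tau}\partial_\mu X_\nu\Sigma^{\mu\nu}dxdt\\
+\int_{Q_\tau}\int_{\R^3}\psi\tilde g\Big((p^0-v\cdot p)\,\omega'\,
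\hat p\cdot\tilde E-(1-\omega)(\hat p-v)\cdot(\tilde E+v\times\tilde B)\Big)
dpdxdt .
\end{multline*}
Since $\Sigma\in\cD$ almost everywhere, \eqref{damp} applies to the first
integral. In the second, the expression in the large parentheses is bounded by
$CP'|\tilde F|$ and vanishes for $p^0\ge P'$. The Cauchy--Schwarz inequality
completes the proof.
\end{proof}

\begin{proposition}[$L^2$ estimate for the ions]\label{slow}
For $\tau\in[0,T]$,
$$
\Big[\int_{\R^6}\psi\tilde g^2\,dpdx\Big]_0^\tau\le
\int_{Q_\tau}\psi\Big((1-\Lambda)\int_{\R^3}\tilde g^2dp
+C_2|\tilde F|^2\Big)dxdt,
$$
where $C_2$ depends only on $P$ and $\|\nabla_pg\|_\infty$.
\end{proposition}

\begin{proof}
Write $\dot\psi=\partial_t\psi+\hat p\cdot\nabla\psi$, so that
$\dot\psi\le-\Lambda\psi$. Testing the equation for $g_\eps$ with $\psi g$, and
using the equation for $g$, we get
\begin{align*}
\Big[\int_{\R^6}\psi gg_\eps\,dpdx\Big]_0^\tau&=\int_{Q_\tau}\int_{\R^3}
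\big(\dot\psi\,gg_\eps+\psi g_\eps K[\tilde F]\cdot\nabla_pg\big)dpdxdt,\\
\Big[\int_{\R^6}\psi g^2\,dpdx\Big]_0^\tau&=\int_{Q_\tau}\int_{\R^3}
\dot\psi\,g^2\,dpdxdt .
\end{align*}
Since $\nabla_p\cdot K[\tilde F]=0$, we have
$\int gK[\tilde F]\cdot\nabla_pg\,dp=0$. Combining these identities with
\eqref{CAS} yields
$$
\Big[\int_{\R^6}\psi\tilde g^2\,dpdx\Big]_0^\tau\le\int_{Q_\tau}\int_{\R^3}
\big(\dot\psi\,\tilde g^2-2\psi\tilde gK[\tilde F]\cdot\nabla_pg\big)dpdxdt,
$$
and the claim follows from the Young inequality.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
By Lemma \ref{dec},
$\frac\delta2|\tilde F|^2\le\delta\Sigma^{00}\le e_v(\Sigma)\le2\Sigma^{00}$.
Choose
$$
\Lambda=\Lambda_0+1+2\delta^{-1}(C_1+C_2),
$$
and add the inequalities of Propositions \ref{fast} and \ref{slow}. The
right-hand side of the sum is nonpositive. Letting $R'\to R$, we find
$$
\delta e^{-\Lambda T}\int_{\Omega_\tau}
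\Big(\Sigma^{00}+\int_{\R^3}\tilde g^2dp\Big)(\tau)\,dx
\le2\int_{\Omega_0}\Big(\Sigma^{00}+\int_{\R^3}\tilde g^2dp\Big)(0)\,dx .
$$
As $\Sigma^{00}=\frac12|\tilde F|^2+\int p^0(\eps f_\eps+\omega g_\eps)\,dp$,
this and \eqref{omega} prove \eqref{main}.

Under \eqref{same}, we have $\cE_\eps(0)=O(\eps)$ and $\cR_\eps(0,P)=0$. The
rates in $L^2$ follow at once. The rate in $L^1$ follows from
$$
\|p^0\tilde g\|_{L^1(\Omega_t\times\R^3)}\le
C(R,P')\,\cE_\eps(t)^{1/2}+\cR_\eps(t,P').
$$
Finally, \eqref{currents} gives $N[f_\eps]-n(1,v)=N[\tilde g]-\bJ[\tilde F]$.
Hence, for every test function $\zeta$ supported in the interior of $\cC$,
\begin{equation}\label{moments}
\Big|\int_{\cC}\zeta\,\big(N[f_\eps]-n(1,v)\big)dxdt\Big|\le
C_\zeta\sup_{0\le t\le T}\big(\|\tilde F\|_{L^2(\Omega_t)}
+\|\tilde g\|_{L^1(\Omega_t\times\R^3)}\big),
\end{equation}
which is $O(\eps^{1/2})$.
\end{proof}

\section{Strong convergence II: the null case}\label{sec5}

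When $|v|=1$, the quantity $e_v(\Theta)$ no longer controls $\Theta^{00}$: it
vanishes on radiation that travels in the direction $v$. The geometric
assumption of Theorem \ref{thm2} ensures that it still controls $D_v(\Theta)$.

\begin{proposition}\label{nullprop}
Let $v$ be a smooth unit vector field on $\cC$ that is geodesic and shear-free.
Then $|D_v(\Theta)|\le4|\nabla v|\,e_v(\Theta)$ for all $\Theta\in\cD$.
\end{proposition}

\begin{proof}
The statement is invariant under rotations, so we may assume that $v=(0,0,1)$
at the point considered. At this point, $|v|=1$ gives $\partial_\mu v_3=0$. The
geodesic condition gives $\partial_tv=-\partial_3v$. The shear-free condition
gives $\partial_1v_1=\partial_2v_2$ and $\partial_1v_2+\partial_2v_1=0$. Since
$\Theta$ is symmetric, it follows that
$$
D_v(\Theta)=\partial_3v_1(\Theta^{01}-\Theta^{31})
+\partial_3v_2(\Theta^{02}-\Theta^{32})
-\partial_1v_1(\Theta^{11}+\Theta^{22}).
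$$
As $e_v(\Theta)=\Theta^{00}-\Theta^{03}$, the claim follows from
\eqref{nullcomp}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
Let $w=E\times B/|B|^2$. Since $E\cdot B=0$ and $|E|<|B|$ on the compact set
$\cC$, we have $E+w\times B=0$ and $|w|\le1-\delta$ for some $\delta>0$. By
\eqref{dec1} and Proposition \ref{nullprop}, both $w$ and $v$ satisfy
\eqref{hyp} with a common constant $\Lambda_0$. For $\eta\in(0,1]$, set
$$
u=(1-\eta)v+\eta w .
$$
The quantities $D_u(\Theta)$, $e_u(\Theta)$ and $E+u\times B$ are affine in $u$.
Hence $u$ satisfies \eqref{hyp} with the same $\Lambda_0$, for every $\eta$.
Moreover, $|u|\le1-\eta\delta$ and $|v-u|\le2\eta$.

We apply Proposition \ref{rel} with $\Lambda=\Lambda_0+1$. Now $g=0$ and
$\Xi=M[\tilde F]+\eps S[f_\eps]$. By \eqref{good},
$$
\big|n(v-u)\cdot(\tilde E+u\times\tilde B)\big|
\le2\eta|n|\sqrt{2e_u(\Xi)}\le e_u(\Xi)+2\eta^2n^2 .
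$$
The term $e_u(\Xi)$ is absorbed by \eqref{damp}. So \eqref{relineq} becomes
$$
\Big[\int_{\R^3}\psi\,e_u(\Xi)\,dx\Big]_0^\tau\le2\eta^2\|n\|_{L^2(\cC)}^2 .
$$
We use $\eta\delta\,\Xi^{00}\le e_u(\Xi)\le2\Xi^{00}$ and let $R'\to R$. This
gives
$$
\cE_\eps(\tau)\le\frac{4e^{\Lambda T}}{\delta}
\Big(\frac{\cE_\eps(0)}{\eta}+\eta\|n\|_{L^2(\cC)}^2\Big).
$$
The theorem follows by taking $\eta=\min\{1,\cE_\eps(0)^{1/2}\}$, or by letting
$\eta\to0$ if $\cE_\eps(0)=0$.
\end{proof}

\section{Sharpness of the rate and of the speed condition}\label{sec6}

The lower bound on the rate comes from plasma oscillations. An initial current
along the magnetic field persists for a time of order $\eps^{1/2}$, and during
this time it builds up an electric field.

\begin{proof}[\textbf{Proof of Theorem \ref{thm3}}]
(i) Let $b=1$ on $\Omega_0$, and consider the solution
$$
E=0,\quad B=(0,0,1),\quad g=0,\quad n=1,\quad v=0
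$$
to (FF). Take the data of Proposition \ref{data}, with $\varphi$ such that
$a:=\int\hat p_3\varphi\,dp>0$. Then $g_\eps=0$. Put
$m=\sup_{0\le t\le T}\|\tilde F\|_{L^2(\Omega_t)}$. The constants below do not
depend on $\eps$.

By Theorem \ref{thm1}, $\int_{\Omega_t}\int p^0f_\eps\,dpdx\le C$. For every
$r>0$,
$$
\int_{\R^3}\frac{f_\eps}{p^0}\,dp\le2\pi r^2\|f^\ini\|_\infty
+r^{-2}\int_{\R^3}p^0f_\eps\,dp .
$$
Optimizing in $r$, we obtain
\begin{equation}\label{inverse}
\Big\|\int_{\R^3}\frac{f_\eps}{p^0}\,dp\Big\|_{L^2(\Omega_t)}\le C .
\end{equation}
Fix $\zeta\in C_c^\infty(\Omega_T)$ with $\int\zeta\,dx=1$, and test the equation
for $f_\eps$ with $\zeta(x)\hat p_3$. This is justified by inserting a cutoff
in $p^0$ and removing it with the help of \eqref{inverse}. We have
$K[F]\cdot\nabla_p\hat p_3=0$ and $|\nabla_p\hat p_3|\le1/p^0$. Thus
\eqref{inverse} gives
$$
\int\zeta\,j_3[f_\eps](t)\,dx\ge a-C\Big(1+\frac m\eps\Big)t .
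$$
Next, we test the third component of
$\partial_t\tilde E=\nabla\times\tilde B+j[f_\eps]$ with $\zeta$. Since
$\tilde E(0)=0$ on $\Omega_0$, we find
$$
Cm\ge\int_0^t\int\zeta\,j_3[f_\eps]\,dxds\ge at-C\Big(1+\frac m\eps\Big)t^2,
\qquad0\le t\le T .
$$
For $t=\eps^{1/2}\le T$ this reads $Cm\ge a\eps^{1/2}-C\eps$, which proves (i).

(ii) By continuity, there are a unit vector $\xi$ and a ball in the interior of
$\cC$ on which $n(1-\xi\cdot v)<0$. Let $\zeta\ge0$ be a nonzero test function
supported in this ball. Since $f_\eps\ge0$ and $|\hat p|<1$, we have
$n[f_\eps]-\xi\cdot j[f_\eps]\ge0$. Therefore
$$
\int_{\cC}\zeta\,(1,-\xi)\cdot\big(N[f_\eps]-n(1,v)\big)dxdt
\ge-\int_{\cC}\zeta\,n(1-\xi\cdot v)\,dxdt>0,
$$
and the middle term depends only on the limit solution and on $\zeta$. The
derivation of \eqref{moments} used only \eqref{currents}, so that inequality
holds here too. It gives the stated lower bound.
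\end{proof}

\end{document}
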